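\documentclass{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem*{corollaryc}{Corollary C}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\hM}{\widehat{M}}
\newcommand{\hY}{\widehat{Y}}
\newcommand{\hN}{\widehat{N}}
\newcommand{\hU}{\widehat{U}}
\newcommand{\Gr}{\mathcal{G}}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title{Fundamental groups of 4-manifolds with nonnegative Ricci curvature}
\author{Claude}
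\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The fundamental group of a complete 4-manifold with nonnegative Ricci curvature is shown to have an abelian subgroup of universally bounded index, which has rank at most two unless the manifold is flat. Thus in dimension four the Fukaya--Yamaguchi conjecture holds with Ricci curvature in place of sectional curvature. No compactness, volume growth or finite generation is assumed. The proof lists the ways in which a sequence of counterexamples could collapse. Most are ruled out directly. In the others we find a closed hypersurface which carries the fundamental group, and exclude it by computing its class in the third homology of that group.
\end{abstract}

\section{Introduction}

Fukaya and Yamaguchi \cite{FY} conjectured that the fundamental group of a complete $n$-manifold with nonnegative sectional curvature has an abelian subgroup whose index is bounded in terms of $n$. Bru\`e, Naber and Semola \cite{BNS4} confirmed this for $n \leq 4$. If only the Ricci curvature is nonnegative, then Kapovitch and Wilking \cite{KW} provide a \emph{nilpotent} subgroup of bounded index. In high dimensions this cannot be improved to an abelian one, either for open manifolds \cite{Wei} or for closed ones \cite{BNS}.

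In dimension three the improvement follows from the classification of manifolds with $\Ric \geq 0$ \cite{Hamilton}, \cite{Liu}. In dimension four there is no classification, and Wu and Yan \cite{WY} have shown that the fundamental group need not even be finitely generated. Huang and Huang \cite{HH} found an abelian subgroup of bounded index for open 4-manifolds whose universal cover has Euclidean volume growth. For other conditions which force virtual abelianness, see \cite{NPZ1}, \cite{NPZ2}.

We show that in dimension four no extra hypothesis is needed. Say that an abelian group has \emph{rank at most two} if each of its finitely generated subgroups can be generated by two elements.

\begin{theorema}
There is a constant $C_0$ such that the fundamental group of every complete Riemannian 4-manifold $M$ with $\Ric \geq 0$ has an abelian subgroup of index at most $C_0$. If $M$ is not flat, then this subgroup can be chosen to have rank at most two.
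\end{theorema}

\begin{remark}
The rank cannot be lowered, as $S^2 \times T^2$ shows. Freeness of the action is essential: the closed counterexamples of \cite{BNS} are built from non-free isometric actions on 4-manifolds with $\Ric > 0$. It is asked in \cite{BNS4} whether $\Ric \geq 0$ forces $\pi_1(M)$ to have a normal abelian subgroup with finitely generated quotient, and Theorem~A answers this in dimension four. Our proof gives no value for $C_0$.
\end{remark}

For finite groups the curvature may have either sign. We also get a bound on mod $p$ Betti numbers, for which the nilpotent bases of \cite{KW} give the value 4. Both statements are proved in Section~\ref{S:Consequences}.

\begin{theoremb}
For each $D$ there is a constant $C(D)$ with the following property. If a closed 4-manifold has $\Ric \geq -3$, diameter at most $D$ and finite fundamental group, then that group contains a product of two cyclic groups with index at most $C(D)$.
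\end{theoremb}

\begin{corollaryc}
If $M$ is a complete non-flat 4-manifold with $\Ric \geq 0$, then $\dim H_1(M; \Z_p) \leq 2$ for every prime $p > C_0$.
\end{corollaryc}

The main idea comes from Wright's classification of quotients of gravitational instantons \cite{Wright}. There the fundamental group is a quotient of that of the space form at infinity. The extensions which survive a group-theoretic case analysis are excluded by the Rokhlin and eta invariants of the space form, because it bounds. Here the space form is replaced by a level set of a harmonic function, which behaves like a nilmanifold, and the invariant is its oriented bordism class over the group $G = \pi_1(M)$, that is, its class in $H_3(G)$.

The difficulty is that a lower Ricci bound does not give a fibration, and that a bordism class is sensitive to every point of the hypersurface, whereas the rescaling theory of \cite{KW} describes almost every point. Section~\ref{S:Circle} deals with this. Its choice of level set is in the spirit of the slicing theorem of Cheeger and Naber \cite{ChN}, and its distance estimate is an integrated form of the flow estimates of \cite{KW}.

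\section{Collapsed limits and short loops}

From now on $M$ and $X$ denote \emph{sequences} of complete oriented pointed 4-manifolds, with $\Ric \geq -o(1)$ unless we say otherwise. We suppress the index $i$, pass to subsequences freely, and make assertions only for large $i$. The word ``bounded'' and the positive constants $c, C$ refer to bounds independent of $i$. Convergence is in the pointed, and where appropriate equivariant, Gromov--Hausdorff sense. The \emph{displacement} of an isometry $g$ at $z$ is $d(z, gz)$, and $\avg$ denotes an average.

We use the following standard facts; most are collected in \cite[Sections 1 and 2]{KW}.

\begin{itemize}
\item[(L1)] A limit which contains a line splits \cite{CC96}, \cite{Gigli}. Each limit has a dimension $d \leq 4$ such that the \emph{regular} points, with tangent cone $\R^d$, are dense, and its isometry group is a Lie group \cite{CoN}. (These two facts need only $\Ric \geq -3$.) We have $d = 4$ exactly when the sequence is noncollapsed, and then the limit has no boundary \cite{CC97}. A compact one-dimensional factor of a limit is a circle or an interval \cite{KL}.

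\item[(L2)] If the limit is a flat 4-manifold, then on compact sets the approximating maps can be replaced by nearby open embeddings \cite[Appendix 1]{CC97}. If it is $\R^4$, then bounded balls contract inside bounded balls.

\item[(L3)] If $X \to \R^k \times K$ with $K$ compact, then normal covers of $X$ converge to a space $\R^k \times \widehat{K}$. The limit of the deck groups acts trivially on $\R^k$, and on $\widehat{K}$ with quotient $K$. By the argument of \cite{CG}, $\widehat{K} = \R^\ell \times K'$ with $K'$ compact.

\item[(L4)] The weak type $(1,1)$, Poincar\'e and segment inequalities hold with uniform constants. For a function $f \geq 0$ lifted to a normal cover, \cite[Lemma 1.6]{KW} and its proof give
\[
\avg_{B_r(\tilde z)} f \leq C \avg_{B_r(z)} f \leq C^2 \avg_{B_{3r}(\tilde z)} f \qquad (r \text{ bounded}).
\]
\end{itemize}

To \emph{blow up} at a regular point is to rescale so slowly that the new limit is $\R^d$ and any given lengths which were $o(1)$ remain $o(1)$.

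\subsection{The scale of the fiber}

Let $v$ be a smooth, uniformly Lipschitz map to $\R^k$, defined on balls whose radii tend to infinity, and let $\Gr = (\langle \nabla v^\alpha, \nabla v^\beta \rangle)$ be its Gram matrix. We say that $v$ is \emph{splitting at $(q, s)$} if for every $R$
\[
\avg_{B_{Rs}(q)} \left( |\Gr - I| + s^2 |\Hess v|^2 \right) \to 0.
\]
In that case $(s^{-1} X, q)$ converges to a product $\R^k \times P$, and $(v - v(q))/s$ converges to the projection \cite[Lemma 2.1]{KW}. That lemma is stated for harmonic maps. Our limits will be noncompact, and the general case follows by harmonic replacement, since $s\Delta v \to 0$ in $L^2$. Conversely, if $(X, p) \to \R^k \times P$, then the projection is a limit of harmonic maps which are splitting at $(p, 1)$ \cite{CC96}. By the Cheng--Yau and Bochner estimates, every sequence of harmonic maps converging to the projection has this property.

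Now let $(X, p) \to \R^k$ with $1 \leq k \leq 3$, and let $v$ be splitting at $(p, 1)$ and converge to the identity. Shrink its domain so that it changes distances by $o(1)$. For $q$ at bounded distance from $p$, put
\[
\rho(q) = \sup \{\, d(q, z) \mid d(q, z) > 2|v(z) - v(q)| \,\}.
\]
Then $\rho(q) = o(1)$, and $\rho(q) > 0$ because $dv$ has a kernel. By definition,
\begin{equation} \label{E:Scale}
d(q, z) \leq \max\{\rho(q),\, 2|v(z) - v(q)|\}.
\end{equation}
Call $q$ \emph{good} if $v$ is splitting at $(q, s)$ for every sequence $s$ with $\rho(q) \leq s \leq 1$. By the weak type inequality, $B_1(p)$ contains good points. The next two lemmas are versions of arguments in \cite{FY} and \cite{KW}.

\begin{lemma} \label{L:Scale}
Let $q$ be good and $\rho = \rho(q)$. Then:
\begin{itemize}
\item[(a)] $(\rho^{-1} X, q) \to \R^k \times K$, where $K$ is compact and has radius $\sqrt{3}/2$ about its base point;
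\item[(b)] $(s^{-1} X, q) \to \R^k$ whenever $s \leq 1$ and $\rho/s \to 0$;
\item[(c)] every loop at $q$ of bounded length is homotopic to a product of loops at $q$ of length at most $10\rho$.
\end{itemize}
\end{lemma}
\begin{proof}
At each scale $s \in [\rho, 1]$ the limit is a product $\R^k \times P$. In such a product, the supremum which defines $\rho$ is $2/\sqrt{3}$ times the radius of $P$. This gives (a) and (b).

For (c), let $g \in \pi_1(X, q)$ have bounded displacement $s > 10\rho$ at $\tilde q$. At scale $s$ the limit of $X$ is $\R^k \times P$, where $P$ has radius at most $1/10$. By (L3), the limit of a minimal geodesic from $\tilde q$ to $g\tilde q$ has constant $\R^k$-coordinate. Its midpoint is therefore within $1/10$ of the orbit of $\tilde q$. So $g$ is a product of two elements of smaller displacement. Since the orbit is discrete, we conclude by induction.
\end{proof}

\subsection{The subgroup of short loops}

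\begin{lemma} \label{L:Short}
Let $(M, p)$ converge, with $\Ric \geq -3$, and let $G = \pi_1(M, p)$ be generated by a set $S$ of loops of bounded length. Then there are normal subgroups $G^0 \leq G$ such that:
\begin{itemize}
\item[(a)] for any $q$ at bounded distance from $p$, the group $G^0$ is generated by loops at $q$ of length $o(1)$;
\item[(b)] $(\tM/G^0, G/G^0)$ converges to a pair $(\hY, \Lambda)$ with $\Lambda$ properly discontinuous, and only boundedly many elements of $G/G^0$ have displacement below a given bound at the base point;
\item[(c)] each finitely presented subgroup $\Lambda' \leq \Lambda$ has a homomorphism to $G/G^0$ under which the image of $\lambda$ converges to $\lambda$. It is onto if $\Lambda'$ contains all limits of elements of $S$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $H$ be the limit of $G$ acting on $\tM$. It is a Lie group, so its identity component $H_0$ is open. Let $G(\delta)$ be generated by the elements which move each point of $B_{1/\delta}(\tilde p)$ by at most $\delta$. Fix $\delta_0$ so small that all limits of these generators of $G(\delta_0)$ lie in $H_0$.

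Every element of $H_0$ is a product of elements arbitrarily close to the identity. Hence a sequence converging into $H_0$ eventually lies in $G(\delta)$, for any fixed $\delta > 0$. It follows that $G(\delta) = G(\delta_0)$ for each fixed $\delta < \delta_0$, and so also for some $\delta = o(1)$. Conjugating by $S$ shows that $G(\delta_0)$ is normal. Two sequences converging into the same component of $H$ eventually lie in the same coset, and a compact set meets only finitely many components. This proves (a) and (b) for $G(\delta_0)$.

Since $\Lambda$ is discrete, the elements of $G/G(\delta_0)$ which converge to the identity form a normal subgroup of bounded order. Let $G^0$ be its preimage. Then (a) and (b) still hold, with the same limit. Moreover, two sequences in $G/G^0$ with the same limit now agree for large $i$. So each relation in $\Lambda$ eventually holds in $G/G^0$, which gives (c).
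\end{proof}

\subsection{Fiber classes}

A proper map from an oriented $n$-manifold to a connected oriented $j$-manifold has a \emph{fiber class} in $H_{n-j}$, Poincar\'e dual to the pullback of the compactly supported orientation class. For a smooth map it is represented by a regular fiber. It is unchanged by proper homotopy, and by restriction to the preimage of a connected open set.

Suppose that the limit of $X$ contains a connected oriented flat 3-manifold $O$ as an open set. Over relatively compact parts of $O$ the approximating maps can be taken continuous, and any two choices are homotopic. So we get a fiber class $\gamma \in H_1(X)$. An orientation-preserving isometry of $X$ which converges to an isometry of $O$ sends $\gamma$ to $\pm\gamma$, with the plus sign if the limit preserves the orientation of $O$.

\begin{lemma} \label{L:Fiber}
If $(X, p) \to \R^3$, then there is a loop $\sigma$ at $p$, with homology class $\gamma$, such that every loop at $p$ of bounded length is homotopic to a power of $\sigma$.
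\end{lemma}
\begin{proof}
Choose a harmonic $v$, and move the base point to a good point $q$. The limit $\R^3 \times K$ in Lemma~\ref{L:Scale} has dimension 4, so $K$ is a circle by (L1). By (L2), a region containing $B_{20\rho}(q)$ is homeomorphic to a product $B^3 \times S^1$, in such a way that $(v - v(q))/\rho$ is close to the projection. Let $\sigma$ be the circle factor. By (\ref{E:Scale}), the fibers of $v$ near $v(q)$ lie in this region, so $\sigma$ represents $\gamma$ when suitably oriented. Now apply Lemma~\ref{L:Scale}(c).
\end{proof}

\section{Setup and strategy}

\begin{definition}
A sequence of groups is \emph{tame} if, along a subsequence, it contains abelian subgroups of bounded index which are generated by two elements. An oriented 4-manifold is \emph{admissible} if $H_3(M'; \Z) = 0$ for each of its connected covers $M'$, including itself.
\end{definition}

\begin{remark} \label{R:Powers}
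To prove tameness we may pass to subgroups of bounded index. The abelian subgroup may also be taken characteristic: if $A_0$ has index $m$, use the subgroup generated by all $m!$-th powers, which lies in $A_0$ and has index at most $m(m!)^2$.
\end{remark}

Both theorems will follow from the next statement.

\begin{prop} \label{P:Main}
Let $M$ be admissible, let $(M, p) \to \R^k$ with $k \geq 1$, and suppose that $G = \pi_1(M, p)$ is generated by loops of bounded length. Then $G$ is tame.
\end{prop}

The proof is by descending induction on $k$, and occupies us until the end of Section~\ref{S:Circle}. If $k = 4$, then $G$ is trivial by (L2). Otherwise, move the base point to a good point and rescale as in Lemma~\ref{L:Scale}. Now $M \to \R^k \times K$, where $K$ is compact and is not a point, and $G$ is still generated by loops of bounded length. Lemma~\ref{L:Short} gives an exact sequence
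\[
1 \to G^0 \to G \to G/G^0 \to 1,
\]
and by (L3) the cover $\hM = \tM/G^0$ converges to
\[
\hY = \R^k \times \R^\ell \times K'.
\]
By Bieberbach's theorem, $\Lambda$ has a subgroup $\Z^\ell$ of finite index which acts on $\R^\ell$ as a lattice of translations. By Lemma~\ref{L:Short}(c), a basis of $\Z^\ell$ gives elements $b_1, \ldots, b_\ell \in G$ which commute modulo $G^0$, and $\langle G^0, b_1, \ldots, b_\ell \rangle$ has bounded index. The dimension $d$ of $\hY$ is at least $k + 1$ and at least $k + \ell$, so Table~\ref{Table:Cases} covers every possibility.

\begin{table}[ht] \caption{The cases of Proposition~\ref{P:Main}} \label{Table:Cases}
\centering
\begin{tabular}{|c|c|c|c|}
\hline
$\ell$ & $d$ & $k$ & Section \\
\hline
\hline
$0$ & any & any & \ref{S:Finite} \\
$\geq 1$ & $4$ & any & \ref{S:Noncollapsed} \\
$1$ & $3$ & $1$ or $2$ & \ref{S:Three} \\
$2$ & $3$ & $1$ & \ref{S:Torus} \\
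$1$ & $2$ & $1$ & \ref{S:Circle} \\
\hline
\end{tabular}
\end{table}

\subsection{Cross-sections} \label{S:Sections}

In the last two rows, $\hM \to \R \times \R^\ell$. Let $A$ be a normal subgroup of $G$ of bounded index in $G^0$, with $A = G^0$ if $\ell = 2$, and put $X = \tM/A$. By (L3), $X$ has the same limit as $\hM$, since a connected space on which a finite group acts transitively is a point. The $b_j$ act on $X$ as commuting isometries, which converge to translations of $\R^\ell$. Use these translations as a basis of $\R^\ell$. When $\ell = 1$, rescale so that the translation has length one.

Let $u$ be the lift to $X$ of a harmonic function on a large ball of $M$ which converges to the coordinate on $\R$. Let $x'$ be a harmonic map on a large ball of $X$ which converges to the coordinate on $\R^\ell$. We make $x'$ equivariant by averaging. Take a smooth compactly supported $\chi \geq 0$ on $\R^\ell$ which is positive on $[-1, 1]^\ell$, and put
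\[
x(z) = \frac{\sum_n \chi(x'(b^{-n} z)) \, (x'(b^{-n} z) + n)}{\sum_n \chi(x'(b^{-n} z))},
\]
where $n \in \Z^\ell$ runs over a sufficiently large bounded neighborhood of $x'(z)$. Then $x(b^n z) = x(z) + n$. The harmonic maps $x' \circ b^{-n} + n - x'$ tend to zero locally uniformly, hence in $C^1$, and their Hessians tend to zero in $L^2$ average. So when $\ell = 1$, the map $v = (u, x)$ is splitting at $(p, 1)$.

Take the region where $|u| < 4$ and $x \in (-1, 2)^\ell$, and identify $z$ with $b^n z$ whenever both lie in it. This gives a manifold $U$, with a proper map $(u, x): U \to (-4, 4) \times T^\ell$ and a local isometry to the admissible manifold
\[
M' = \tM / \langle A, b_1, \ldots, b_\ell \rangle.
\]
The $\Z^\ell$-cover $\hU$ of $U$ maps equivariantly to $X$, and this map is an embedding on any bounded range of $x$. In particular, a loop in $U$ with winding vector $n$ represents $b^n$ modulo $A$. A \emph{cross-section} is a regular level set $N = \{u = t\} \subset U$. It is a closed oriented 3-manifold, possibly disconnected, and it is null-homologous in $M'$.

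\subsection{Cross-sections which bound}

The following two lemmas are the only places where admissibility is used. In both, $M'$ is a connected manifold with $H_3(M'; \Z) = 0$, and $N$ is a closed oriented 3-manifold with a map to $M'$.

\begin{lemma} \label{L:Rank}
Let $\pi_1(M')$ be abelian and generated by $g_1, g_2, g_3$, and let $f: N \to T^j$ with $1 \leq j \leq 3$. Suppose that each loop in $N$ with winding vector $n$ represents $g_1^{n_1} \cdots g_j^{n_j}$ modulo $\langle g_{j+1}, \ldots, g_3 \rangle$. Suppose also that the fiber class of $f$ is represented in $M'$ by a torus $T^{3-j}$ whose coordinate circles represent $g_{j+1}, \ldots, g_3$. Then $\pi_1(M')$ is generated by two elements.
\end{lemma}
\begin{proof}
Otherwise the $g_\alpha$ form a basis of $H_1(M'; \Z_p)$ for some prime $p$. Let $\xi_1, \xi_2, \xi_3$ be the dual basis. On $N$, the classes $\xi_1, \ldots, \xi_j$ are pulled back from the coordinate classes of $T^j$. So the value of $\xi_1 \xi_2 \xi_3$ on $[N]$ is, up to sign, the value of $\xi_{j+1} \cdots \xi_3$ on the fiber class, which is $\pm 1$. But $[N] = 0$ in $H_3(M')$.
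\end{proof}

\begin{lemma} \label{L:Bounding}
Let $\Gamma = \pi_1(M')$ be generated by $a, b, \gamma$, where $Z = \langle \gamma \rangle$ is central and $[a, b] \in Z$. Suppose that $f: N \to T^2$ has the following properties:
\begin{itemize}
\item[(i)] each loop in $N$ with winding vector $(n_1, n_2)$ represents $a^{n_1} b^{n_2}$ modulo $Z$;
\item[(ii)] the classes in $Z$ of the components of a regular fiber of $f$ have product $\gamma$.
\end{itemize}
Then $\Gamma$ is abelian and is generated by two elements.
\end{lemma}
\begin{proof}
We write $Z$ additively. After a linear change of coordinates on $T^2$, we may assume that $Q = \Gamma/Z$ is $\Z/k_1 \times \Z/k_2$, with $k_1, k_2 \geq 0$ and with factors generated by $a$ and $b$. Let $n$ be the order of $[a, b]$, with $n = 0$ if the order is infinite. Since $a^{k_1}$ and $b^{k_2}$ are central, $n$ divides $k_1$ and $k_2$. Suppose that $n \neq 1$.

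Consider the homology spectral sequence of the fibration $BZ \to B\Gamma \to BQ$. By (i), the map $N \to B\Gamma$ factors up to homotopy through the pullback of this fibration to $T^2$. For the pullback, the projection from $H_3$ to $E^2_{2,1} = H_2(T^2; Z)$ is given by intersecting with the fiber over a point. So by (ii) and naturality, the class of $N$ in $H_3(\Gamma)$ has filtration two, and is represented in $E^2_{2,1} = H_2(Q; Z)$ by $\pm[T^2] \otimes \gamma$. This class is zero, because it comes from $H_3(M')$. The only differential which enters $E_{2,1}$ is $d^2: H_4(Q) \to H_2(Q; Z)$, which is, up to sign, cap product with the extension class $e \in H^2(Q; Z)$ \cite{HS}. Therefore
\begin{equation} \label{E:Cap}
[T^2] \otimes \gamma = w \cap e \qquad \text{for some } w \in H_4(Q).
\end{equation}
If $n = 0$, then $Q = \Z^2$ and $w = 0$. This forces $Z = 0$, which is absurd. So $n \geq 2$.

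Let $\xi, \eta \in H^1(Q; \Z_n)$ be the two coordinates, and map $\Z_n$ to $Z$ by $1 \mapsto [a, b]$. The class $\pm\xi\eta$ has the same commutator pairing as $e$, so their difference is the class of an abelian extension. Hence
\[
e = e_1 + e_2 \pm \xi\eta,
\]
where $e_j$ is pulled back from $\Z/k_j$. By the K\"unneth formula, $w = r_1 w_1 + r_2 w_2$, where $w_1 = [L_1 \times S^1]$, $w_2 = [S^1 \times L_2]$, and $L_j$ is the standard 3-dimensional lens space in $B(\Z/k_j)$. The term $w_j$ is absent if $k_j = 0$.

If $k_1 > 0$, project (\ref{E:Cap}) to $H_2(\Z/k_1; Z) = \{\, \zeta \in Z \mid k_1 \zeta = 0 \,\}$. A product with a positive-dimensional class from the second factor maps to zero. This accounts for the left side, and for every term on the right except $r_1 w_1 \cap \xi\eta$. By Poincar\'e duality in $L_1$, the class $w_1 \cap \xi\eta$ maps to an element of order $n$. So $n$ divides $r_1$, and likewise $r_2$. Thus $[T^2] \otimes \gamma$ is divisible by $n$.

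Evaluating $\xi\eta$ on it, we find that $\gamma = 0$ in $Z/nZ$. But $\gamma$ generates the cyclic group $Z$, which has an element of order $n \geq 2$. This is a contradiction, so $\Gamma$ is abelian. Finally, apply Lemma~\ref{L:Rank} with $j = 2$.
\end{proof}

\section{Elementary cases}

\subsection{Finite limit group} \label{S:Finite}

If $\ell = 0$, then $\Lambda$ is finite and $G^0$ has bounded index. Blow up $\hM$ at a regular point. The new limit is $\R^d$ with $d > k$, so $G^0$ is tame by Lemma~\ref{L:Short}(a) and the induction hypothesis.

\subsection{Noncollapsed limit} \label{S:Noncollapsed}

If $d = 4$, the same blow-up shows that $G^0$ is trivial. So the $b_j$ commute and generate a subgroup of bounded index, and we are done if $\ell \leq 2$. If $\ell = 3$, then $\tM \to \R^4$. By (L2) we can construct, one skeleton at a time, a map $T^3 \to \tM/\langle b_1, b_2, b_3 \rangle$ whose coordinate circles represent the $b_j$. Now apply Lemma~\ref{L:Rank} with $N = T^3$ and $f$ the identity.

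\subsection{Three-dimensional limit with one translation} \label{S:Three}

Suppose that $d = 3$ and $\ell \geq 1$. Then $K'$ is a point, a circle or an interval, so the interior of $\hY$ is a connected orientable flat 3-manifold. Let $\gamma \in H_1(\hM)$ be the fiber class over it. Blowing up at an interior point and applying Lemma~\ref{L:Fiber}, we find that $G^0$ is cyclic, hence equal to $H_1(\hM)$, and is generated by $\gamma$. Each $b_j$ converges to an isometry of $\hY$, so $b_j \gamma b_j^{-1} = \gamma^{\pm 1}$. If $\ell = 1$, then $\langle \gamma, b_1^2 \rangle$ is an abelian subgroup of bounded index.

\section{Torus case} \label{S:Torus}

Suppose that $\ell = 2$ and $\hY = \R^3$. As we just saw, $G^0$ is generated by the fiber class $\gamma$. The limits of $b_1$ and $b_2$ are translations, which preserve orientation, so both elements commute with $\gamma$. Also $[b_1, b_2] \in G^0$.

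Take any cross-section $N$, and let $f = x: N \to T^2$. Property (i) of Lemma~\ref{L:Bounding} was observed in Section~\ref{S:Sections}. A fiber of $f$ lifts to a fiber of $(u, x)$ in $\hM$, so (ii) holds for a suitable orientation. Thus the subgroup $\langle \gamma, b_1, b_2 \rangle$, which has bounded index, is abelian and is generated by two elements.

\section{Circle case} \label{S:Circle}

Suppose finally that $k = \ell = 1$ and $\hY = \R^2$, and write $b = b_1$. By the induction hypothesis applied to $\hM$, the group $G^0$ is tame. So in Section~\ref{S:Sections} we may take $A$ to be abelian (Remark~\ref{R:Powers}). Then
\[
A = \pi_1(X) = H_1(X),
\]
and the displacement of an element of $A$ is a well-defined function on $X$. As $A$ has bounded index in $G^0$, it is generated by loops of bounded length. It is enough to prove that $\langle A, b \rangle$ is tame. We may replace $b$ by a bounded power, which replaces $U$ and $N$ by finite covers.

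\subsection{Choice of the cross-section}

Let $v = (u, x)$, let $L \geq 1$ bound its Lipschitz constant, and put $h = |\Hess v|$. Since $u$ is harmonic on $U$, the flux $V = \int_{\{u = t\}} |\nabla u|$ does not depend on the regular value $t$. The coarea formula gives $\int_U |\nabla u|^2 = 8V$, so $\vol U = (8 + o(1))V$. Hence $\int_U (|\Gr - I| + h + h^2) = o(V)$.

Push this measure forward by $u$, and apply the Hardy--Littlewood maximal inequality on the line together with Sard's theorem. We get a regular value $t \in (-1, 1)$ and a sequence $\theta \to 0$ such that
\begin{equation} \label{E:Maximal}
\int_{U \cap \{|u - t| < r\}} \left( |\Gr - I| + h + h^2 \right) \leq \theta r V \qquad \text{for all } 0 < r \leq 3.
\end{equation}
Let $N = \{u = t\}$, and let $\hN \subset \hU$ be its preimage. We move along $\hN$ using the vector field
\[
W = |\nabla u|^2 \nabla x - \langle \nabla u, \nabla x \rangle \nabla u,
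\]
which satisfies $Wu = 0$, $Wx = \det \Gr \geq 0$ and $|\nabla W| \leq Ch$. Fix a smooth $\phi: \R \to [0, 1]$ which is supported in $(-1, 1)$ and equals 1 on $[-\frac12, \frac12]$. For $r \leq 1$ and a Lipschitz function $F$, define
\[
I_r(F, \tau) = \int_{\hU} \phi\Big(\frac{u - t}{r}\Big) \, \phi\Big(\frac{x - \tau}{r}\Big) \, F \det \Gr.
\]
Because $Wu = 0$ and $Wx = \det \Gr$, integration by parts gives
\[
\frac{d}{d\tau} I_r(F, \tau) = \int_{\hU} \phi\Big(\frac{u - t}{r}\Big) \, \phi\Big(\frac{x - \tau}{r}\Big) \dv(FW).
\]
So for $\tau, \tau' \in [-J, J]$,
\begin{equation} \label{E:Flux}
|I_r(F, \tau) - I_r(F, \tau')| \leq C r \int_{\{|u - t| < r,\ |x| < J + 1\}} \left( |WF| + |F| h \right).
\end{equation}

\begin{claim} \label{C:Good}
The function $x$ takes every real value on $\hN$. Every sequence $z \in \hN$ is good, and $V \leq C\rho(z)^2$.
\end{claim}
\begin{proof}
The function $I_r(1, \cdot)$ has period one, and by (\ref{E:Maximal}) and (\ref{E:Flux}) its oscillation is at most $C\theta r^2 V$. Since $\det \Gr = |\nabla u|^2 + O(|\Gr - I|)$, the coarea formula shows that its mean is $r^2 V (\int \phi)^2 + O(\theta r^2 V)$. Hence
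\[
\vol\{|u - t| < r,\ |x - \tau| < r\} \geq c r^2 V \qquad \text{for all } \tau \text{ and all } r \leq 1.
\]
Letting $r \to 0$ proves the first assertion.

Now let $z \in \hN$. By equivariance we may assume that $|x(z)| \leq 1$. For $r \geq \rho(z)$, the inequality (\ref{E:Scale}) puts the box of half-width $r/4$ about $v(z)$ inside the closed ball of radius $r$ about $z$. So
\[
\vol B_r(z) \geq c r^2 V \qquad \text{for } \rho(z) \leq r \leq 1.
\]
Taking $r = \rho(z)$ and using Bishop's inequality gives $V \leq C\rho(z)^2$.

Put $r_0 = 1/(10L)$. For $\rho(z) \leq r \leq r_0$, the ball $B_{2r}(z)$ embeds in $U \cap \{|u - t| < 2Lr\}$. So (\ref{E:Maximal}) gives
\[
r^2 \avg_{B_{2r}(z)} h^2 \leq C\theta r.
\]
As $|\nabla \Gr| \leq Ch$, the Poincar\'e inequality bounds the mean oscillation of $\Gr$ on $B_r(z)$ by $C(\theta r)^{1/2}$. This is summable over dyadic scales, and at scale $r_0$ the average of $|\Gr - I|$ is $o(1)$. Therefore that average is $o(1)$ on all these balls, and $z$ is good.
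\end{proof}

By Lemma~\ref{L:Scale}, each sequence $z \in \hN$ now gives a limit $\R^2 \times K$ at the scale $\rho(z)$, where $K$ has dimension one or two. Either some such $K$ has dimension two, or all of them have dimension one.

\subsection{Two-dimensional fiber}

Suppose that $K$ has dimension two for a sequence $z_0 \in \hN$ with $|x(z_0)| \leq 1$. Put $\rho = \rho(z_0)$ and $s = 100L\rho$. Then $\vol B_\rho(z_0) \geq c\rho^4$. Let $S$ and $S'$ be the sets of elements of $A$ whose displacement at $z_0$ is at most $10\rho$ and at most $8s$, respectively. By Lemma~\ref{L:Scale}(c), $S$ generates $A$. By volume comparison in $\tM$, both sets have bounded cardinality.

\begin{claim} \label{C:Monodromy}
For each fixed $j \geq 0$ and all large $i$, we have $b^{-j} S b^j \subset S'$.
\end{claim}
\begin{proof}
For $g \in S$ and $z \in X$, put
\[
F(z) = \int_{\tM} \phi\Big(\frac{d(\tilde z, w)}{s}\Big) \, \phi\Big(\frac{d(g\tilde z, w)}{s}\Big) \, dw.
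\]
This does not depend on the lift $\tilde z$, since $A$ is abelian. We have $0 \leq F \leq Cs^4$, and wherever $F > 0$ the displacement of $g$ is less than $2s$. On $B_\rho(z_0)$ we have $F \geq cs^4$, and $\det \Gr$ has average $1 + o(1)$. Hence $I_s(F, x(z_0)) \geq cs^8$.

To differentiate $F$, move $\tilde z$, $g\tilde z$ and $w$ simultaneously along the lift of $W$. The volume element changes at the rate $\dv W$. By the first variation formula, the length of a minimal geodesic $[\tilde z, w]$ changes at a rate of at most $\int_{[\tilde z, w]} |\nabla W|$. The contribution of $g\tilde z$ has the same bound as that of $\tilde z$, by invariance. So almost everywhere
\[
|WF(z)| \leq C \int_{B_s(\tilde z)} \Big( h(w) + \frac{1}{s} \int_{[\tilde z, w]} h \Big) \, dw.
\]
Apply the segment inequality in $\tM$, where balls of radius $Cs$ have volume $O(s^4)$, and compare averages by (L4). This gives
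\[
\int_{B_s(z)} |WF| \leq C s^4 \int_{B_{8s}(z)} h
\]
for every ball under consideration. Cover the domain of integration in (\ref{E:Flux}) by such balls, with bounded overlap. By (\ref{E:Maximal}) and Claim~\ref{C:Good},
\[
|I_s(F, x(z_0) + j) - I_s(F, x(z_0))| \leq C(j + 1)\theta s^6 V \leq C(j + 1)\theta s^8.
\]
Hence $I_s(F, x(z_0) + j) > 0$. So $g$ has displacement less than $2s$ at some point $z$ with $|v(z) - v(b^j z_0)| < \sqrt{2}\, s$. Since $\rho(b^j z_0) = \rho$, the inequality (\ref{E:Scale}) puts $z$ within $3s$ of $b^j z_0$. Thus $g$ has displacement at most $8s$ at $b^j z_0$, as required.
\end{proof}

There are only boundedly many maps from $S$ to $S'$. So two distinct bounded powers of $b$ induce the same one, and a bounded positive power of $b$ centralizes $A$. Replacing $b$ by this power, we may assume that $\langle A, b \rangle$ is abelian.

It remains to bound the number of generators. Apply Lemma~\ref{L:Short} to $(\rho^{-1} X, z_0)$. The subgroup $A^0$ is trivial, as in Section~\ref{S:Noncollapsed}. So $A$ is a quotient of an abelian group $\Lambda_1$, which acts properly and cocompactly on a two-dimensional space $\R^{\ell'} \times K''$ with $K''$ compact. If $\ell' \leq 1$, then $A$ has a cyclic subgroup of bounded index, and we are done.

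If $\ell' = 2$, then $\Lambda_1$ is an abelian crystallographic group, hence a lattice, and $K$ is a flat torus. By (L2), a region containing $B_{20\rho}(z_0)$ is a product $B^2 \times T^2$, in which $(v - v(z_0))/\rho$ is close to the projection. By (\ref{E:Scale}), the torus represents the fiber class of the circle-valued map $x$ on $N$. Its coordinate circles generate $A$, since $S$ does. Lemma~\ref{L:Rank} with $j = 1$ shows that $\langle A, b \rangle$ is generated by two elements.

\subsection{One-dimensional fibers}

Suppose now that $K$ always has dimension one. By compactness, there is a sequence $\varepsilon \to 0$ with the following property. For every $z \in \hN$, the ball of radius $1/\varepsilon$ about $z$ in the metric rescaled by $\rho(z)^{-1}$ has a continuous $\varepsilon$-approximation
\[
\big( (v - v(z))/\rho(z),\ y_z \big)
\]
to a ball in $\R^2 \times K_z$. Here $K_z$ is a circle or an interval, of radius $\sqrt{3}/2$ about its base point.

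Let $z, z' \in \hN$ with $d(z, z') \leq C\rho(z)$. By Lemma~\ref{L:Scale}(a) and (b), the ratio $\rho(z')/\rho(z)$ is bounded above and below. In the limit, the two approximations give product decompositions of the same space with the same projection to $\R^2$. So $K_z$ and $K_{z'}$ are of the same type, and $y_z$ and $y_{z'}$ agree up to a similarity and an error $o(1)$. Comparing radii, $\rho(z')/\rho(z)$ is within $o(1)$ of $[\frac12, 2]$, and it tends to 1 in the case of circles.

Using Claim~\ref{C:Good}, choose a chain of points $z_j \in \hN$, for $j \in \Z$, such that
\[
z_{j+m} = b z_j, \qquad \rho_j/10 \leq x(z_{j+1}) - x(z_j) \leq \rho_j,
\]
where $\rho_j = \rho(z_j)$. Note that $m \to \infty$. Write $K_j$ and $y_j$ for the data at $z_j$. By (\ref{E:Scale}), each point of $\hN$ with $x(z_j) \leq x \leq x(z_{j+1})$ lies within $2\rho_j$ of $z_j$. In particular, all the $K_j$ are of the same type.

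Orient $K_0$ and transport the orientation along the chain. After replacing $b$ by $b^2$, we may assume that $b$ preserves these orientations. The fiber class over the interior of $\R^2 \times K_j$ is then the same element $\gamma \in H_1(X) = A$ for consecutive values of $j$, and so for all $j$. Comparing $z_0$ with $z_m = bz_0$ shows that $b$ commutes with $\gamma$. Thus $Z = \langle \gamma \rangle$ is central in $\langle A, b \rangle$.

Blowing up and applying Lemma~\ref{L:Fiber} gives the following:
\begin{itemize}
\item[$(*)$] a loop of length $o(\rho_j)$ at distance $O(\rho_j)$ from $z_j$ represents an element of $Z$, provided that $y_j$ stays away from the endpoints when $K_j$ is an interval.
\end{itemize}
This holds for every sequence of such loops, and so it holds uniformly in $j$.

\medskip
\noindent\emph{Intervals.} Apply Lemma~\ref{L:Short} to $(\rho_0^{-1} X, z_0)$. By $(*)$, the subgroup $A^0$ lies in $Z$. The cover $\tM/A^0$ is collapsed at this scale, by Lemma~\ref{L:Short}(b), because $X$ is. So the limit of $A/A^0$ is an abelian group which acts properly on a one-dimensional space, with quotient an interval. If the group were infinite, then by (L3) the space would be a line. The group would then consist of translations, and the quotient would be a circle. So the group is finite, $Z$ has bounded index in $A$, and $\langle \gamma, b \rangle$ is the required abelian subgroup.

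\medskip
\noindent\emph{Circles.} Identify the $K_j$ with $\R/\Z$, one after another, so that $y_j$ and $y_{j+1}$ differ by $o(1)$. After $m$ steps we return to $y_0 \circ b^{-1}$ up to a rotation. Since $m \to \infty$, we can spread this rotation evenly over the steps, and so arrange that $y_{j+m} = y_j \circ b^{-1}$. For fixed $R$, let $\Omega_R$ be the union of the balls $B_{R\rho_j}(z_j)$. On the part of $\Omega_R$ where $x(z_j) \leq x \leq x(z_{j+1})$, interpolate between $y_j$ and $y_{j+1}$ linearly in $x$. This defines a $b$-invariant map
\[
y: \Omega_R \to \R/\Z,
\]
which is within $o(1)$ of $y_j$ on $B_{R\rho_j}(z_j)$. The set $\Omega_5$ is connected and contains $\hN$.

A loop in $B_{100\rho_j}(z_j)$ with $y$-winding zero has null-homotopic image in $\R^2 \times K_j$. Triangulate a null-homotopy finely and lift its vertices. This writes the loop, in homology, as a sum of loops of length $o(\rho_j)$. So its class lies in $Z$ by $(*)$. Hence there is an $a_j \in A$ such that each loop in this ball with $y$-winding $n$ represents $a_j^n$ modulo $Z$.

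Consecutive balls share a loop of winding one, so all the $a_j$ are congruent to one element $a$ modulo $Z$. Comparing $j = 0$ with $j = m$ gives $[a, b] \in Z$. By Lemma~\ref{L:Scale}(c), $A = \langle a, \gamma \rangle$.

Now take any loop in $\Omega_5$. Cut it into short arcs, join the cut points to nearby points $z_j$, and join consecutive $z_j$ by minimal geodesics. Since these geodesics form a line, the loop is homologous in $\Omega_{100}$ to a sum of loops, each contained in one ball $B_{100\rho_j}(z_j)$. Therefore every loop in $\Omega_5$ with $y$-winding $n$ represents $a^n$ modulo $Z$.

Multiplying $b$ by an element of $A$ does not change its action on $X$. So we may assume that $b$ is represented by a loop in $\Omega_5/\langle b \rangle$ with $x$-winding one and $y$-winding zero. It follows that
\[
f = (y, x): N \to T^2
\]
has property (i) of Lemma~\ref{L:Bounding}. By (\ref{E:Scale}), a fiber of $f$ near $z_0$ lifts to a fiber of $(u, x, y)$ inside $B_{2\rho_0}(z_0)$. Its class in $H_1(X)$ is $\gamma^{\pm 1}$, so (ii) holds for a suitable orientation. By Lemma~\ref{L:Bounding}, the group $\langle A, b \rangle = \langle a, b, \gamma \rangle$ is abelian and is generated by two elements.

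This completes the proof of Proposition~\ref{P:Main}.

\section{Consequences} \label{S:Consequences}

\begin{proof}[Proof of Theorem B]
Suppose that the theorem fails for some $D$. Then there is a sequence $M$ satisfying its hypotheses whose fundamental groups $G$ are not tame. After passing to orientation covers, enlarging $D$ and scaling up, we may assume that $M$ is oriented and that $\diam M = D$. Every cover $M'$ is closed and has finite fundamental group, so $H_3(M'; \Z) = H^1(M'; \Z) = 0$. Thus $M$ is admissible.

By the Diameter Ratio Theorem of \cite{KW}, a closed manifold with $\Ric \geq -3$, diameter $D$ and finite fundamental group has a universal cover of diameter bounded in terms of $D$. So the subgroup $G^0$ of Lemma~\ref{L:Short} has bounded index. The limit of $\tM/G^0$ has diameter at least $D$, so its dimension is positive. Blow up at a regular point. Then Proposition~\ref{P:Main} shows that $G^0$ is tame, a contradiction.
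\end{proof}

For Theorem~A we first dispose of the manifolds which need not be admissible.

\begin{prop} \label{P:Split}
Theorem~A holds, with a uniform constant, for manifolds whose universal cover is isometric to $\R^k \times K$ with $K$ compact and $k \geq 1$.
\end{prop}
\begin{proof}
Isometries preserve the product structure. If $K$ is a point, then $M$ is flat and retracts onto a closed flat manifold, so Bieberbach's theorems apply. Otherwise $K$ is simply connected, of dimension two or three.

Let $\dim K = 2$. The stabilizer in $G = \pi_1(M)$ of a point of $\R^2$ acts freely on the sphere $K$, so it has order at most two. Hence $G$ has a subgroup of bounded index which is a central extension of a discrete group of translations of $\R^2$ by a group of order at most two. The squares of the lifts of a basis generate the required subgroup.

Let $\dim K = 3$. The Ricci flow deforms $K$ to a round sphere and preserves its isometries \cite{Hamilton}, so we may regard these as elements of $O(4)$. Up to index two, $G$ is generated by a finite normal subgroup $F$, which acts freely on $S^3$, and at most one further element $b$. By Jordan's theorem, $F$ has an abelian subgroup of bounded index, which is cyclic because it acts freely. By Remark~\ref{R:Powers}, we can take this subgroup $\langle g \rangle$ to be characteristic. The conjugates of $g$ by powers of $b$ lie in $\langle g \rangle$ and have the same eigenvalues as $g$. By freeness, an element of $\langle g \rangle$ is determined by its eigenvalue on one fixed complex eigenvector of $g$. So there are at most four such conjugates, and $\langle g, b^j \rangle$ is abelian for some $1 \leq j \leq 4$.
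\end{proof}

\begin{proof}[Proof of Theorem A]
We may assume that $M$ is oriented and is not covered by Proposition~\ref{P:Split}. If $M$ is closed, then $\pi_1(M)$ is finite \cite{CG}, and Theorem~B applies after scaling. So let $M$ be open. Shen and Sormani \cite{SS} proved that an orientable open $n$-manifold with $\Ric \geq 0$ has $H_{n-1}(\,\cdot\,; \Z) = 0$ unless it is the Riemannian product of a line and a closed manifold. If some cover of $M$ were such a product, then $\tM$ would be as in Proposition~\ref{P:Split}, by \cite{CG}. So $M$ is admissible.

Suppose first that no constant works for finitely generated groups. Then there is a sequence of such manifolds whose groups $G$ are finitely generated and not tame. Scale down so that $G$ is generated by loops at $p$ of length $o(1)$. In Lemma~\ref{L:Short}, the limits of these generators lie in the stabilizer of the base point, which is finite. So $G^0$ has bounded index. The limit $\hY$ is noncompact, so its dimension is positive. Blowing up at a regular point and applying Proposition~\ref{P:Main} gives a contradiction. This yields a constant $C_0$ for finitely generated groups.

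In general, write $\pi_1(M)$ as an increasing union of finitely generated groups $G_j$, each of which is the fundamental group of a cover of $M$. The set of abelian subgroups of $G_j$ which have two generators and index at most $C_0$ is finite and nonempty. Intersection with $G_j$ maps the set for $G_{j+1}$ to the set for $G_j$. By K\"onig's lemma there is a compatible sequence of such subgroups. Their union is abelian, has rank at most two, and has index at most $C_0$.
\end{proof}

\begin{proof}[Proof of Corollary C]
Let $A \leq \pi_1(M)$ be the subgroup given by Theorem~A. Its image in $H_1(M; \Z_p)$ has index at most $C_0 < p$, and so is the whole group. Three independent classes would lie in the image of a finitely generated subgroup of $A$, which is generated by two elements.
\end{proof}

\end{document}
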